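\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\P{{\bf P}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\TT{{\mathbb T}}
\def\D{{\cal D}}
\def\K{{\cal K}}
\def\T{{\cal T}}
\def\V{{\cal V}}
\def\QQ{{\cal Q}}
\def\Mb{\overline{\cal M}}
\def\tX{\widetilde{X}}
\def\Cor{{\rm Cor}}
\def\Cob{{\rm Cob}}
\def\Ob{{\rm Ob}}
\def\rank{{\rm rank}\,}
\newcommand{\head}[1]{\vspace{2mm}\noindent{\bf #1: }}
\newcommand{\done}{\hfill$\Box$\vspace{2mm}}

\begin{document}

\begin{center}
{\LARGE The Orbifold Cup Product on Cochains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

The cup product of a space is defined already on cochains, with any coefficients, and there it is associative and commutative up to a coherent system of homotopies. Massey products, Steenrod operations and rational homotopy theory all come from this system. For an almost complex orbifold $X$, Chen and Ruan constructed a product on the real cohomology of the twisted sectors. They proved that it is graded, associative and deformation invariant, and that it extends the ordinary cup product \cite[Theorem 4.1.5]{CR}. Their product is defined by integrating cohomology classes, so one may ask how much structure on cochains lies behind it.

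Commutativity on cochains is measured by the little discs operads $\E_k$. An $\E_1$-algebra is coherently associative, an $\E_2$-algebra is coherently braided, and an $\E_\infty$-algebra is coherently commutative. Let $R$ be a commutative ring, or more generally an $\E_\infty$-algebra over the complex cobordism spectrum $MU$. The main result of this paper is the following.

\begin{quote}
{\em The orbifold cup product of every almost complex orbifold lifts to an $\E_k$-algebra over $R$, compatibly with ordinary cochains, if and only if $k\leq 2$ or $R$ is rational.}
\end{quote}

\noindent
The precise statements are Theorems 4.1.2, 4.1.3 and 4.1.4. The $\E_2$-structure is framed, and it belongs to a field theory defined for surfaces of all genera. Over $\Q$ we obtain a commutative differential graded algebra, which is a strictly finer invariant than the Chen--Ruan ring (Example 5.3). At each prime $p$, the $\E_3$-structure fails for a Gorenstein quotient of projective space by a cyclic group of order prime to $p$. So inverting the orders of the isotropy groups does not remove the obstruction.

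Let us compare this with earlier work. Abramovich, Graber and Vistoli \cite{AGV} defined the product in the algebraic setting with integer coefficients. Fantechi and G\"ottsche \cite{FG} refined it for global quotients, and Jarvis, Kaufmann and Kimura \cite{JKK} extended it to $K$-theory. The formulas for the obstruction bundle in \cite{CH,JKK,H} give short proofs of associativity. A homological version appears in \cite{BGNX}. These results concern cohomology, Chow or $K$-groups. On the level of forms, Chen and Hu \cite{CH} use formal fractional Thom forms for abelian orbifolds, and Kaufmann \cite{K} treats global quotients with identities that hold up to exact forms. Higher operations were constructed for the quotient of a point by Chataur and Menichi \cite{CM}, and a categorified action of stable curves for smooth varieties by Mann and Robalo \cite{MR}. To our knowledge, even an $\E_1$-structure was not available for a general orbifold.

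Our construction replaces the $\bar\partial$-operator by the intersection form on the twisted cohomology of a surface with boundary. The obstruction bundle and the normal bundle in the Chen--Ruan formula combine into one nonnegative subspace for this form. Such subspaces glue without any excess term, and they form a convex set. Several ingredients are borrowed. The form is familiar from Deligne and Mostow \cite{DM}, and the gluing argument is that of Novikov additivity. The correspondences of Section 2 are a smooth version of Voevodsky's framed correspondences \cite{GP}. Rational commutativity uses theorems of Drummond-Cole \cite{D} and of Guill\'en Santos, Navarro, Pascual and Roig \cite{GNPR}. Power operations have been used before to obstruct roots and truncations in structured rings; see \cite{SVW} and \cite[Example 1.7]{B}.

\section{Recollections on Stacks and Thom Spectra}

We use the language of $\infty$-categories \cite{L}. An orbifold is regarded as a separated stack on the site of smooth manifolds. It need not be compact, connected or reduced. Maps and fiber products are those of stacks.

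We need the following facts about sheaves of spaces on this site \cite{ADH}. Equivalences are detected on stalks. The constant sheaf functor has a left adjoint $\Pi$, which preserves finite products and turns smooth homotopies into homotopies. It sends an orbifold $Y$ to its classifying space. By the cohomology of $Y$ we mean that of $\Pi Y$.

Throughout, $R$ is an $\E_\infty$-algebra over $MU$. An ordinary commutative ring is an example, through $MU\to H\Z$. We call $R$ {\it rational} if $\pi_0R$ is a $\Q$-algebra. The Thom spectrum of $\Z\times BU$ is a graded $\E_\infty$-ring. Extending scalars to $R$ gives a graded $\E_\infty$-ring $R_\bullet$ with $R_w=R[2w]$ for $w\in\Z$. We call $w$ the {\it weight}, and put $R^{per}=\bigoplus_wR_w$. The Euler class of a complex bundle of rank $r$ has degree $0$ and weight $r$.

Let $\D_R$ be the symmetric monoidal $\infty$-category of $R_\bullet$-modules in $\Q$-graded spectra. Its objects with only integral weights form a copy of the category of $R$-modules. Rational weights are needed only because degree shifting numbers can be fractional.

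\head{Definition 2.1}{\it A Thom correspondence from an orbifold $Y'$ to an orbifold $Y$ consists of a diagram
$$
Y'\stackrel{f}{\longleftarrow}U\stackrel{q}{\longrightarrow}Y
$$
with $q$ a representable local diffeomorphism, a complex vector bundle $E$ on $U$, and a smooth section $s$ of $E$ whose zero set $Z$ is separated and proper over $Y$. Only the germ along $Z$ is retained.}

\vspace{2mm}

Formally, $(E,s,f)$ is a section over $Z$ of the inverse image, under $q|_Z$, of the stack of such triples on $Y$. Thus the correspondences from $Y'$ to a varying target form a stack $\Cor(Y')$. It is a commutative monoid under disjoint union. A smooth map $Y\to Y'$ is a correspondence with $U=Y$ and $E=0$.

Correspondences are composed by taking the fiber product of the $U$'s and the direct sum of the pairs $(E,s)$. Cartesian products are formed in the same way. A {\it family} over a manifold $S$ is a correspondence from $Y'$ to $S\times Y$, and families are composed over $S$. We get a symmetric monoidal category $\Cor$ enriched in stacks. Applying $\Pi$ to its morphism stacks gives a symmetric monoidal $\infty$-category $\Pi\Cor$.

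A {\it weighted} orbifold is one with a locally constant function $\iota:Y\to\Q$. These functions add on products. A correspondence is {\it homogeneous} if $\rank E=\iota\circ f-\iota\circ q$ along $Z$.

\head{Proposition 2.2}{\it The functor $Y\mapsto R^{per}\otimes\Sigma^\infty_+\Pi Y$ extends from smooth maps to a symmetric monoidal functor from $(\Pi\Cor)^{op}$ to $R^{per}$-modules. On weighted orbifolds and homogeneous correspondences it lifts to $\D_R$, with each component of $Y$ placed in weight $-\iota$.}

\head{Proof}Let $\V_r=[\C^r/GL_r(\C)]$ be the stack of rank $r$ bundles with a section. Let $\TT_r$ be the pointed sheaf obtained by collapsing the open substack where the section has no zeros. Direct sum makes $\TT=\bigvee_{r\geq0}\TT_r$ a commutative monoid for the smash product. Let $\F$ be the free functor from pointed sheaves to sheaves of $\E_\infty$-monoids. It is symmetric monoidal for the tensor product of \cite{GGN}.

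A triple $(E,s,f)$ on a manifold $S$ is a correspondence with $U=S$, and it is the empty correspondence if $s$ has no zeros. This defines a map
$$
\F(\TT\wedge Y'_+)\longrightarrow\Cor(Y').\leqno(2.1)
$$
Consider the stalks at $y\in S$. The stalk of the left side is the free symmetric monoidal groupoid on the germs of triples with $s(y)=0$. On the right side, $Z\to S$ is proper, separated and locally injective. So over a small neighborhood of $y$ it is a finite disjoint union of pieces, one for each point above $y$, and each piece is determined by one such germ. Hence (2.1) is an equivalence.

Therefore $\Cor(Y')$ is the free $\F\TT$-module on $Y'$, and module maps $\Cor(Y)\to\Cor(Y')$ are the same as correspondences from $Y'$ to $Y$. Composition with a given correspondence commutes with disjoint union and with adding a pair $(E,s)$, so it is the module map in question. Likewise, the Cartesian product is the bilinear map exhibiting $\Cor(Y\times Y')$ as the tensor product of $\Cor(Y)$ and $\Cor(Y')$. All these sheaves take values in groupoids, so there are no further coherences to compare. Thus $\Cor^{op}$ is a full enriched symmetric monoidal subcategory of $\F\TT$-modules.

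Now $\Pi$ followed by group completion is a symmetric monoidal functor to spectra which preserves colimits \cite{GGN}. It takes $\F W$ to $\Sigma^\infty\Pi W$. In particular it takes $\F\TT$ to the Thom spectrum of $\coprod_rBU(r)$, which maps to $R^{per}$ as an $\E_\infty$-ring. Extend scalars along this map. The resulting functor turns tensoring with a sheaf $S$ into tensoring with $\Pi S$, so it factors through $(\Pi\Cor)^{op}$. For the last assertion, repeat the argument with graded sheaves, putting $\TT_r$ in weight $r$. \done

Taking duals gives a lax symmetric monoidal functor on $\Pi\Cor$. A correspondence from $Y'$ to $Y$ thus maps the cochains of $Y'$ to those of $Y$.

Suppose that $Z\subset U$ is a suborbifold and that $ds$ is injective on its normal bundle $\nu$. Using Riemannian metrics, identify the germ of $U$ with that of $\nu$. Write $f=\exp\phi$, where $\phi$ is a fiber preserving germ from $\nu$ to $(f|_Z)^*TY'$ which vanishes on $Z$. Let $m_t$ be multiplication by $t\in\R$ on $\nu$. Then
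$$
\bigl(m_t^*E,\ \ t^{-1}s\circ m_t,\ \ \exp(t^{-1}\phi\circ m_t)\bigr)\leqno(2.2)
$$
extends smoothly over $t=0$. In this family of correspondences, the zero set and the first derivatives of $s$ and $f$ along it are constant. At $t=0$ the bundle is pulled back from $Z$, and $s$ and $\phi$ are linear.

\head{Lemma 2.3}{\it Suppose also that $ds(\nu)$ is a complex subbundle of $E|_Z$. Then the induced map on cohomology is $\alpha\mapsto q_*(f^*\alpha\cdot e(E/\nu))$, where $q_*$ is the Gysin map of the proper immersion $q:Z\to Y$.}

\head{Proof}Set $t=0$ in (2.2) and split $E|_Z=\nu\oplus E/\nu$. The result is a composite of three correspondences. The first is the map $f|_Z$. The second is $E/\nu$ with the zero section, which multiplies by the Euler class. The third is $\nu$ with its tautological section, which is the Pontryagin--Thom collapse of the immersion (cf.\ \cite{KS}). \done

\section{Orbifold Cochains}

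From now on $X$ is an almost complex orbifold of complex dimension $d$, with a Hermitian metric.

\subsection{Twisted sectors and ghost maps}

For a finite complex $K$, let $X^K$ be the stack whose $S$-points are the functors from the fundamental groupoid of $K$ to $X(S)$. These are the ghost maps of \cite{CR}, with an arbitrary source. If $K$ is connected, then over a chart $[V/G]$ of $X$ it is
$$
\Bigl[\,\coprod_{\rho:\pi_1K\to G}V^{\rho}\ \Big/\ G\,\Bigr],\leqno(3.1.1)
$$
where $V^\rho$ is the fixed set of the image of $\rho$. So $X^K$ is an orbifold. By van Kampen's theorem,
$$
X^{K\cup_cK'}=X^K\times_{X^c}X^{K'}\leqno(3.1.2)
$$
for a common subcomplex $c$. A point $z\in X^K$ pulls $TX$ back to a unitary local system $\T$ on $K$ with finite monodromy, and $T_zX^K=H^0(K;\T)$.

The orbifold $X^{S^1}$ is the union $\tX=\coprod_{(g)}X_{(g)}$ of all sectors. We normalize this identification so that, at a point $(y,g)$, the sections of $\T$ are the functions $\xi:\R\to T_yV$ with $\xi(\theta+2\pi)=g\,\xi(\theta)$. For a pair of pants, $X^K$ is the orbifold $\tX_2$ of triples $(y,g_1,g_2)$.

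\subsection{Degree shifting and orbifold cochains}

If $g$ acts on $T_yV$ with eigenvalues $e^{2\pi ia_j}$, $0\leq a_j<1$, its degree shifting number is $\iota_{(g)}=\sum_ja_j$. This makes $\tX$ a weighted orbifold. We call $X$ an $SL$-orbifold if all $\iota_{(g)}$ are integers.

Let $C(Y;R)\in\D_R$ be the cochains of $Y$. Its part of weight $w\in\Z$ is the spectrum of maps from $\Pi Y$ to $R_w$. It is an $\E_\infty$-algebra. Write $\langle a\rangle$ for raising weights by $a$.

\head{Definition 3.2.1}{\it The orbifold cochains of $X$ are
$$
C_{orb}(X;R)=\prod_{(g)}C(X_{(g)};R)\langle\iota_{(g)}\rangle\ \in\ \D_R.
$$
We denote by $u:C(X;R)\to C_{orb}(X;R)$ the inclusion of the nontwisted factor.}

\vspace{2mm}

This is the dual of the object attached to $\tX$ by Proposition 2.2. A class of degree $j$ and weight $w$ on the sector $X_{(g)}$ is an element of $R^{j+2w-2\iota_{(g)}}(X_{(g)})$, so its orbifold degree is $j+2w$. For $R=\R$ and finitely many sectors we recover $H^*_{orb}(X)$, repeated periodically in the weight. For an $SL$-orbifold nothing is lost by keeping only the weight zero part.

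\section{Orbifold Cup Product and Orbifold Cochain Algebra}

\subsection{The product and its models}

Let $e_1,e_2,q:\tX_2\to\tX$ send $(y,g_1,g_2)$ to $(y,g_1)$, $(y,g_2)$ and $(y,g_1g_2)$. The obstruction bundle $\Ob$ on $\tX_2$ has fiber $(H^{0,1}(P)\otimes T_yV)^G$. Here $G=\langle g_1,g_2\rangle$, and $P$ is the $G$-cover of the sphere with three branch points and monodromies $g_1,g_2,(g_1g_2)^{-1}$. The orbifold cup product is
$$
\alpha\cup_{orb}\beta=q_*\bigl(e_1^*\alpha\cdot e_2^*\beta\cdot e(\Ob)\bigr).\leqno(4.1.1)
$$
This makes sense for every $R$. For $R=\R$ it is the product of \cite[Definition 4.1.3]{CR}, because $q_*$ is adjoint to $q^*$ under orbifold integration.

\head{Definition 4.1.1}{\it Let $1\leq k\leq\infty$. An $\E_k$-model of $X$ over $R$ is an $\E_k$-algebra structure on $C_{orb}(X;R)$ which induces $\cup_{orb}$ on cohomology, together with a refinement of $u$ to a map of $\E_k$-algebras.}

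\vspace{2mm}

Let $\Cob$ be the following symmetric monoidal $(2,1)$-category. Its objects are finite unions of standard circles. Its morphisms are compact oriented cobordisms with parametrized boundary, in which every component has an outgoing circle. Its $2$-morphisms are isotopy classes of homeomorphisms relative to the boundary. The connected surfaces of genus zero with one outgoing circle form an operad, which is equivalent to the framed little discs operad $f\E_2$ (cf.\ \cite{G}). Let $\Mb$ be the Deligne--Mumford operad, with $\Mb(m)=\Mb_{0,m+1}$ for $m\geq2$ and $\Mb(1)$ a point.

\head{Theorem 4.1.2}{\it For every $X$ and $R$, the orbifold cochains $C_{orb}(X;R)$ form an $f\E_2$-algebra with the following properties.
\begin{enumerate}
\item It induces $\cup_{orb}$, and $u$ is a map of $f\E_2$-algebras. In particular, $X$ has an $\E_2$-model over $R$.
\item It is functorial for restriction to open subsets of $X$.
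\item Up to equivalence, it is independent of the metric and invariant under deformation of the almost complex structure.
\item After forgetting weights, it is obtained by duality from a symmetric monoidal functor from $\Cob^{op}$ to $R^{per}$-modules, which sends the circle to $R^{per}\otimes\Sigma^\infty_+\Pi\tX$.
\end{enumerate}}

\head{Theorem 4.1.3}{\it If the orders of the isotropy groups of $X$ are invertible in $\pi_0R$, the operations of positive arity extend to an action of $\Mb$. If $R$ is rational, then $X$ has an $\E_\infty$-model over $R$ with properties 2 and 3 above.}

\vspace{2mm}

In particular, the Chen--Ruan ring of an $SL$-orbifold is the cohomology of a commutative differential graded algebra over the rational cochains of $X$, functorial for open subsets. For general $X$ the same holds with the additional grading by weight.

\head{Theorem 4.1.4}{\it Let $p$ be a prime which is not invertible in $\pi_0R$, and put $N=6p+1$. Let the group $\mu_N$ of $N$-th roots of unity act on $\P^{pN-1}$ by multiplying the first $N$ coordinates. Then the $SL$-orbifold $[\P^{pN-1}/\mu_N]$ has no $\E_3$-model over $R$.

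Consequently, every almost complex orbifold has an $\E_k$-model over $R$ if and only if $k\leq2$ or $R$ is rational.}

\vspace{2mm}

Theorem 4.1.4 excludes all $\E_3$-models, whether or not they extend the structure of Theorem 4.1.2. The three theorems are proved in Sections 4.3, 4.4 and 4.5.

\subsection{Ghost maps from surfaces with boundary}

Let $\Sigma$ be a morphism of $\Cob$ from $m$ circles to $n$ circles. Restriction to the boundary gives
$$
\tX^m\stackrel{f}{\longleftarrow}X^\Sigma\stackrel{q}{\longrightarrow}\tX^n.
$$
Every component of $\Sigma$ has an outgoing circle, so (3.1.1) shows that $q$ is a proper representable immersion. Let $\nu$ be its normal bundle. On $X^\Sigma$ we have the complex vector bundles
$$
T_{in}=H^0(\partial_{in}\Sigma;\T),\qquad T_{out}=H^0(\partial_{out}\Sigma;\T),\qquad H_\Sigma=H^1(\Sigma,\partial\Sigma;\T).
$$
The first two are $f^*T\tX^m$ and $q^*T\tX^n$. The sequence of the pair is
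$$
0\to TX^\Sigma\to T_{out}\oplus T_{in}\stackrel{\delta}{\longrightarrow}H_\Sigma\to H^1(\Sigma;\T).\leqno(4.2.1)
$$
Its maps have locally constant rank, since the isomorphism type of $\T$ is locally constant. A flat section which vanishes on the outgoing boundary is zero. Hence $\delta$ is injective on $T_{in}$.

The metric of $\T$, taken linear in the first variable, defines a Hermitian form on $H_\Sigma$:
$$
\langle a,b\rangle=-i\int_\Sigma(a\wedge b).
$$
By Poincar\'e--Lefschetz duality, its radical is the image of $\delta$. A subspace is {\it nonnegative} if $\langle a,a\rangle\geq0$ on it. A nonnegative subspace is maximal exactly when its dimension is the sum of the positive index and the nullity. In that case it contains the radical.

\head{Definition 4.2.1}{\it A subbundle $E\subset H_\Sigma$ is admissible if $E\cap\delta T_{in}=0$ and $\widehat E=E\oplus\delta T_{in}$ is a maximal nonnegative subspace in every fiber.}

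\vspace{2mm}

Since $\widehat E$ contains the image of $\delta$, there are unique linear maps $\sigma:T_{out}\to E$ and $\lambda:T_{out}\to T_{in}$ with
$$
\delta(v,\lambda v)=\sigma v.\leqno(4.2.2)
$$
By (4.2.1), the kernel of $\sigma$ is $TX^\Sigma$, and $\lambda=df$ on this kernel. So $\sigma$ embeds $\nu$ in $E$.

\head{Lemma 4.2.2}{\it Let $\Sigma$ be connected of genus zero, with incoming sectors $g_1,\dots,g_m$ and one outgoing sector $g_0$. Let $E$ be admissible. Then
$$
\rank E=\sum_{j=1}^m\iota_{(g_j)}-\iota_{(g_0)}.
$$
If $m=2$, then $E/\nu\cong\Ob$.}

\head{Proof}Identify the interior of $\Sigma$ with a punctured sphere. Let $G$ be the monodromy group, $P$ the associated branched $G$-cover of the sphere, and $T$ the fiber of $\T$. The quotient of $H_\Sigma$ by its radical is its image in $H^1(\Sigma;\T)$, which is
$$
(H^1(P;\C)\otimes T)^G=(H^{0,1}(P)\otimes T)^G\oplus(H^{1,0}(P)\otimes T)^G.
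$$
The summands are orthogonal. The form is positive definite on the first and negative definite on the second. Now $E/\nu=\widehat E/{\rm im}\,\delta$ is a maximal nonnegative subspace of this quotient, so it projects isomorphically onto the first summand. This proves the second assertion.

The Riemann--Roch formula for orbicurves \cite[Proposition 4.2.2]{CR} gives
$$
\dim T^G-\dim(H^{0,1}(P)\otimes T)^G=d-\sum_{j=1}^m\iota_{(g_j)}-\iota_{(g_0^{-1})}.
$$
Combine this with $\rank\nu=\dim T^{g_0}-\dim T^G$ and $\iota_{(g_0)}+\iota_{(g_0^{-1})}=d-\dim T^{g_0}$. \done

Next let $\Sigma''=\Sigma\cup_c\Sigma'$, where $c=\partial_{in}\Sigma=\partial_{out}\Sigma'$. We pull all bundles back to $X^{\Sigma''}$. Extension by zero is a map $j:H_\Sigma\oplus H_{\Sigma'}\to H_{\Sigma''}$ which preserves the forms.

\head{Lemma 4.2.3}{\it If $E$ and $E'$ are admissible for $\Sigma$ and $\Sigma'$, then $j$ maps $E\oplus E'$ isomorphically onto an admissible subbundle $E''$ for $\Sigma''$. Under this isomorphism,
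$$
\sigma''=(\sigma,\ \sigma'\lambda),\qquad\lambda''=\lambda'\lambda.\leqno(4.2.3)
$$}

\head{Proof}Put $T_c=H^0(c;\T)$. The triple $(\Sigma'',\partial\Sigma''\cup c,\partial\Sigma'')$ gives an exact sequence
$$
T_c\longrightarrow H_\Sigma\oplus H_{\Sigma'}\stackrel{j}{\longrightarrow}H_{\Sigma''}\longrightarrow H^1(c;\T).\leqno(4.2.4)
$$
Its first map is $w\mapsto(\delta(0,w),\delta'(w,0))$. In particular $\ker j\subset\widehat E\oplus\widehat E'$.

We claim that the nonnegative subspace $W=j(\widehat E\oplus\widehat E')$ is maximal. It contains the isotropic subspace $I=j\,\delta(0,T_c)$. By Stokes' theorem, for $a\in H_{\Sigma''}$,
$$
\langle j\,\delta(0,w),a\rangle=\pm i\int_c(w,a).
$$
Duality on $c$ and (4.2.4) therefore give $I^\perp={\rm im}\,j$. Let $W_1\supset W$ be nonnegative. The Cauchy--Schwarz inequality on $W_1$ shows that $W_1\perp I$, so $W_1\subset{\rm im}\,j$. The subspace $j^{-1}W_1$ is nonnegative and contains $\widehat E\oplus\widehat E'$, which is maximal by its dimension. Hence $W_1=W$, as claimed.

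In $\widehat E\oplus\widehat E'=E\oplus\delta(0,T_c)\oplus\widehat E'$, the kernel of $j$ is the graph of a map $\delta(0,T_c)\to\widehat E'$. So $j$ maps $E\oplus\widehat E'$ isomorphically onto $W$. It also carries $\delta'T'_{in}$ onto $\delta''T''_{in}$. Thus $j$ is injective on $E\oplus E'$, with admissible image.

Finally, (4.2.4) gives $j(\delta(v,w),\delta'(w,w'))=\delta''(v,w')$ for all $v,w,w'$. Take $w=\lambda v$ and $w'=\lambda'w$. Then $\delta''(v,\lambda'\lambda v)=j(\sigma v,\sigma'\lambda v)\in E''$, and (4.2.3) follows from the uniqueness in (4.2.2). \done

\subsection{Proof of coherence}

Formula (4.2.3) is the chain rule for a composite of Thom correspondences. We therefore consider all correspondences whose first derivatives are $\sigma$ and $\lambda$.

\head{Definition 4.3.1}{\it A thickening of $\Sigma$ over a manifold $S$ consists of
\begin{enumerate}
\item an admissible subbundle $E$ of the pullback of $H_\Sigma$ to $S\times X^\Sigma$;
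\item a family $(U,\tilde E,s,\tilde f)$ over $S$ of Thom correspondences from $\tX^m$ to $\tX^n$;
\item an identification of the zero set of $s$ with $S\times X^\Sigma$ over $S\times\tX^n$, and isomorphisms of the restrictions of $\tilde E$ and $\tilde f$ with $E$ and $f$.
\end{enumerate}
Along the zero set, the derivatives of $s$ and $\tilde f$ in the directions of $\tX^n$ are required to be $\sigma$ and $\lambda$. We denote the stack of thickenings by $\K_\Sigma$.}

\head{Lemma 4.3.2}{\it The space $\Pi\K_\Sigma$ is contractible.}

\head{Proof}For every thickening, the exponential map identifies the germ of $U$ with the germ of $S\times\nu$. Each admissible $E$ has a linear thickening, given by the pullback of $E$, the section $\sigma|_\nu$ and the map $\exp\circ\lambda|_\nu$. Formula (2.2) is a smooth homotopy $\R\times\K_\Sigma\to\K_\Sigma$. It joins the identity to the map which replaces a thickening by the linear one with the same $E$. So $\K_\Sigma$ is smoothly homotopy equivalent to the sheaf of admissible subbundles.

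Choose a splitting of bundles
$$
H_\Sigma=\delta T_{in}\oplus H_0\oplus H_+\oplus H_-,
$$
where the first two summands make up the radical, and $H_+$ and $H_-$ are orthogonal and definite of the indicated sign. The admissible subbundles are exactly the graphs of the maps
$$
(a,b):H_0\oplus H_+\longrightarrow\delta T_{in}\oplus H_-
$$
such that $b$ vanishes on $H_0$ and has norm at most $1$ on $H_+$. Multiply $(a,b)$ by a smooth function $\R\to[0,1]$ which takes both values $0$ and $1$. This contracts the sheaf to the point $(a,b)=0$. \done

\head{Proof of Theorem 4.1.2}Every component of $\Sigma$ meets the boundary. So $X^\Sigma$ can be defined using the fundamental groupoid based at $\partial\Sigma$, and $H_\Sigma$ is the space of $1$-cocycles on this groupoid which vanish on the boundary. Isotopy classes of homeomorphisms act on these data, and hence on thickenings.

Define a category $\QQ$, enriched in stacks, with the same objects as $\Cob$. A morphism over $S$ is, locally on $S$, a surface with a thickening. The morphism stacks are thus disjoint unions of the quotients $[\K_\Sigma/\Gamma_\Sigma]$, where $\Gamma_\Sigma$ is the mapping class group.

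To compose morphisms, we glue the surfaces and compose the correspondences. By (3.1.2), the zero set of the composite is $S\times X^{\Sigma''}$. By Lemma 4.2.3, the restriction $E\oplus E'$ of its bundle is identified with an admissible subbundle. By (4.2.3) and the chain rule, the derivatives are $\sigma''$ and $\lambda''$. So the composite is a thickening. Disjoint unions of surfaces correspond to Cartesian products. For a cylinder, $q$ is an equivalence and $E=0$, so its only thickening is the identity correspondence.

An isomorphism between morphisms of $\QQ$ is determined by its images in $\Cob$ and $\Cor$. The associativity, unit and symmetry constraints of these two categories respect the identifications in Definition 4.3.1, because the isomorphisms (3.1.2) and extension by zero are transitive. So the constraints lift to $\QQ$, and the lifts inherit the coherence identities. We obtain symmetric monoidal functors
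$$
\Cob\longleftarrow\Pi\QQ\longrightarrow\Pi\Cor.
$$
By Lemma 4.3.2, $\Pi[\K_\Sigma/\Gamma_\Sigma]=B\Gamma_\Sigma$, so the left functor is an equivalence. Proposition 2.2 now gives the functor in assertion 4.

Restrict to connected surfaces of genus zero with one outgoing circle. Their thickenings are homogeneous by Lemma 4.2.2. Hence the object of $\D_R$ attached to $\tX$ is an $f\E_2$-coalgebra, and its dual $C_{orb}(X;R)$ is an $f\E_2$-algebra. By Lemmas 2.3 and 4.2.2, the pair of pants induces (4.1.1).

The map $u$ comes from the correspondence $X=X\hookrightarrow\tX$ with $E=0$. Capping the incoming circles turns $\Sigma$ into a disc, so the part of $X^\Sigma$ with nontwisted inputs is $X$. On this part, $q$ is an open embedding, $E=0$, and $f$ is the diagonal. The composite of $u^{\times m}$ with any thickening is therefore the diagonal correspondence followed by $u$. These identifications are again instances of (3.1.2), so they are compatible with gluing. Thus $u$ is a map of algebras over the operad of thickenings. This proves assertion 1.

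For connected $\Sigma$, a point of $X^\Sigma$ and all its boundary values lie over the same point of the underlying space of $X$. So a thickening for $X$ restricts to one for each open subset, compatibly with composition. This proves assertion 2.

For assertion 3, take a path of almost complex structures and Hermitian metrics, constant for $t\leq0$ and for $t\geq1$. Setting $t={\rm Re}\,z$ makes $X\times\C$ almost Hermitian. Let $D$ be a disc in either of the two constant regions. By assertion 2, restriction from $X\times\C$ to $X\times D$ is a map of algebras. It is an equivalence, since it is one on each sector. In genus zero with one outgoing circle, the product of a thickening for $X$ with the diagonal of $D$ is a thickening for $X\times D$. So pullback from $X$ to $X\times D$ is also an equivalence of algebras. All these maps commute with $u$. \done

\subsection{Proof of rational commutativity}

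We use three known results.

\begin{itemize}
\item[(a)] The operad $\Mb$ is the homotopy pushout of $f\E_2^{nu}\leftarrow S^1\to *$. Here $f\E_2^{nu}$ is the part of positive arity, and $S^1$ and $*$ are operads concentrated in arity one \cite[Theorem 1.1]{D}. So an $\Mb$-algebra is an $f\E_2^{nu}$-algebra with a trivialization of the circle action.
\item[(b)] The operad of chains $C_*(\Mb;\Q)$ is quasi-isomorphic to its homology \cite{GNPR}. We fix such an equivalence, inducing the identity on homology.
\item[(c)] Unital $\E_\infty$-algebras are equivalent to nonunital $\E_\infty$-algebras which have a unit up to homotopy, with the maps that preserve it up to homotopy \cite[Section 5.4.4]{L}.
\end{itemize}

\head{Proof of Theorem 4.1.3}The cylinder has a unique thickening, and this is an equivalence of stacks. So the circle $f\E_2(1)=B\Z$ acts on $C_{orb}(X;R)$ through an action on the stack $\tX$. This action covers the identity of the underlying space $|\tX|$. Since $|\tX|$ represents a sheaf of sets, the projection $\tX\to|\tX|$ is equivariant for the trivial action in a unique way.

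Locally, $\Pi\tX\to|\tX|$ is equivalent to $BG\to *$, where $|G|$ is invertible in $\pi_0R$. So it induces an equivalence on cochains, and this trivializes the circle action. By (a), the cochains $C_{orb}(X;R)$ form an $\Mb$-algebra.

The trivialization is compatible with $u$, with restrictions, and with the equivalences used for deformation invariance. Applying (a) to diagrams, we see that all these are maps of $\Mb$-algebras. On $C(X;R)$ the trivialization is the tautological one. So the $\Mb$-structure there is the restriction of the usual commutative structure.

If $R$ is rational, then $\D_R$ is $\Q$-linear, and $\Mb$-algebras are algebras over $C_*(\Mb;\Q)$. The spaces $\Mb(m)$ are connected, so $H_0(\Mb;\Q)$ is the nonunital commutative operad. Restrict the action along
$$
H_0(\Mb;\Q)\hookrightarrow H_*(\Mb;\Q)\simeq C_*(\Mb;\Q).
$$
We get a nonunital $\E_\infty$-algebra with the same binary product. The displayed map is a section of the augmentation $C_*(\Mb;\Q)\to H_0(\Mb;\Q)$, so $C(X;R)$ receives its usual structure. The unit of the $f\E_2$-algebra is a unit up to homotopy, and all our maps preserve it. Now apply (c). \done

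\subsection{Proof of sharpness}

Let $B_n$ be the space of $n$ unordered distinct points in $\R^3$. The free $\E_3$-space on a point is $\coprod_nB_n$. So an element $x\in\pi_0A$ of an $\E_3$-ring determines a multiplicative $\E_3$-map $\coprod_nB_n\to\Omega^\infty A$. Its components are the power operations $P_n(x)\in A^0(B_n)$, which are natural in $A$. We keep the notation $N=6p+1$.

\head{Lemma 4.5.1}{\it If $x^{(p-1)N+1}=0$, then $P_p(x^N)=0$.}

\head{Proof}Let $\kappa:B_p\to B_{pN}$ replace each point by a cluster of $N$ points. Let $\tau:B_{6p}\to B_{pN}$ add $pN-6p=(p-1)N+1$ distant points. Since the power operations form an $\E_3$-map,
$$
P_p(x^N)=\kappa^*P_{pN}(x),\qquad\tau^*P_{pN}(x)=x^{(p-1)N+1}P_{6p}(x)=0.
$$
So $P_{pN}(x)$ factors through the cofiber of $\Sigma^\infty_+\tau$.

Adding a point induces an isomorphism $H_i(B_n;\Z)\to H_i(B_{n+1};\Z)$ for $n\geq2i$ \cite[Proposition A.1]{S}. Hence this cofiber is $3p$-connected. But $B_p$ is a manifold of dimension $3p$, so every map from $\Sigma^\infty_+B_p$ to the cofiber is null. \done

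\head{Lemma 4.5.2}{\it Suppose that $R$ is $p$-local and $p$ is not invertible in $\pi_0R$. Let $h$ be the Euler class of $L={\cal O}(1)$ in the $\E_\infty$-algebra $C(\P^{pN-1};R)$. Then $P_p(h^N)\neq0$.}

\head{Proof}Write the complex permutation bundle of rank $p$ on $B_p$ as $\C\oplus W$. The Euler class is an $\E_\infty$-map from $\coprod_rBU(r)$ to the multiplicative space of $R^{per}$. Therefore
$$
P_p(h^N)=e\bigl(L^{\oplus N}\otimes(\C\oplus W)\bigr)=h^N\,e(L\otimes W)^N\leqno(4.5.1)
$$
in $R^*(B_p)[h]/(h^{pN})$.

By F. Cohen's computation \cite[Section 5]{C}, the map $H^i({\mathfrak S}_p;\Z/p)\to H^i(B_p;\Z/p)$ is an isomorphism for $i\leq2p-2$, and its target vanishes for larger $i$. For $p=2$ this is clear from $B_2\simeq\R P^2$. So the reduced mod $p$ cohomology of $B_p$ has two generators, in degrees $2p-3$ and $2p-2$, joined by the Bockstein. Hence $p$-locally
$$
\Sigma^\infty B_p\simeq S^{2p-3}\cup_pe^{2p-2}.
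$$
Let $\epsilon\in MU_{(p)}^{2p-2}(B_p)$ be the class pulled back from the top cell. It generates the even reduced cohomology as a module over $MU^*_{(p)}$, and $\epsilon^2=0$ for degree reasons.

The Euler class of the reduced permutation representation restricts on the cyclic group of order $p$ to $(p-1)!\,t^{p-1}$, where $t$ is the Chern class of a faithful character. This is nonzero modulo $p$. So $e(W)=a_0\epsilon$, with $a_0$ a unit of $\Z_{(p)}$. It follows that
$$
e(L\otimes W)=h^{p-1}+\epsilon\,(a_0+a_1h+a_2h^2+\cdots),\qquad a_i\in MU^*_{(p)}.
$$
Substituting in (4.5.1), we find that the coefficient of $h^{pN-p+1}$ is $Na_0\epsilon$. Note that $pN-p+1<pN$ and that $Na_0$ is a unit.

Finally, there is an exact sequence
$$
\pi_0R\stackrel{p}{\longrightarrow}\pi_0R\longrightarrow\widetilde R^{2p-2}(B_p)
$$
whose second map sends $1$ to $\epsilon$. Since $p$ is not invertible, $\epsilon\neq0$ in $R$-cohomology. \done

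\head{Proof of Theorem 4.1.4}Let $X=[\P^{pN-1}/\mu_N]$ and $g=e^{2\pi i/N}$. For $0<j<N$, the fixed set of $g^j$ has two components,
$$
F=\{z_1=\cdots=z_N=0\}\cong\P^{(p-1)N-1}\qquad\mbox{and}\qquad F'\cong\P^{N-1}.
$$
Their degree shifting numbers are $j$ and $(p-1)(N-j)$, so $X$ is an $SL$-orbifold.

Linearize $L={\cal O}(1)$ so that $z_1,\dots,z_N$ are invariant sections, and put $h=e(L)$. Let $x$ be the class $1$ on the sector $(F,g)$. Both $x$ and $h$ have degree $0$ and weight $1$.

We compute the powers of $x$ by (4.1.1) and Lemma 4.2.2. Consider the component of $\tX_2$ labelled $(F,g^j,g)$. For $j+1<N$, the map $q$ is an equivalence onto the sector $(F,g^{j+1})$, and $\rank E=0$. For $j+1=N$, it is the embedding $[F/\mu_N]\to X$, and $\rank E=N=\rank\nu$. In both cases $\Ob=0$. Since $F$ is the transverse zero set of a section of $L^{\oplus N}$, we get
$$
x^N=u(h^N),\qquad x^{(p-1)N+1}=\bigl(h^{(p-1)N}|_{[F/\mu_N]}\bigr)\,x.\leqno(4.5.2)
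$$

Suppose that $X$ has an $\E_3$-model over $R$. Let $\widehat R$ be the $p$-completion of $R$. It is $p$-local, and $p$ is not invertible in it, since $\widehat R/p=R/p\neq0$. Completion is lax symmetric monoidal and commutes with limits. So completing in each weight, and then summing over the weights, gives a map of $\E_3$-rings
$$
u:\ \bigoplus_wC(X;\widehat R)_w\longrightarrow A=\bigoplus_wC_{orb}(X;\widehat R)_w.
$$
It is split injective as a map of spectra. The relations (4.5.2) persist in $A$.

The map $F\to[F/\mu_N]$ is an isomorphism on homology with coefficients in $\Z[1/N]$, hence on $\widehat R$-cohomology. As $\dim_\C F<(p-1)N$, the second relation gives $x^{(p-1)N+1}=0$ in $A$. By Lemma 4.5.1,
$$
u\bigl(P_p(h^N)\bigr)=P_p(x^N)=0.
$$
Since $u$ is split, $P_p(h^N)=0$. Pulling back to $\P^{pN-1}$ contradicts Lemma 4.5.2.

For the last assertion, note that $R$ is rational exactly when every prime is invertible in $\pi_0R$, and that an $\E_k$-model restricts to an $\E_l$-model for $l\leq k$. Now combine the above with Theorems 4.1.2 and 4.1.3. \done

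\section{Examples}

\head{Example 5.1-A cone point}Let $X=[\C/\mu_r]$, and let $\Sigma$ be a pair of pants whose inputs have degree shifting numbers $a_1,a_2\in(0,1)$. Then $H_\Sigma$ is a line. If $a_1+a_2<1$, it is negative and $E=0$. If $a_1+a_2=1$, it is null and $E=\nu$. If $a_1+a_2>1$, it is positive and $E=\Ob$. Thus the Gysin map and the Euler class in (4.1.1) are the null and the positive case of one construction.

\head{Example 5.2-A point with a group action}For $X=[pt/G]$ all the bundles vanish, and each surface has a unique thickening. The operation of $\Sigma$ is pullback along $f$, followed by transfer along the finite covering $q$. Operations of this kind define the string topology of $BG$ in \cite{CM}. Over $\C$ the algebra is the center of the group ring, as in \cite[Example 5.4]{CR}.

\head{Example 5.3-Linking numbers}Let $K_1\sqcup K_2\subset S^3$ be an oriented link. Let $X$ be the orbifold with underlying space $S^1\times S^3$ and isotropy $\Z/2$ along the tori $F_i=S^1\times K_i$. Choose a nowhere zero vector field on $S^3$ which is longitudinal near the link. Together with the direction of $S^1$ and the orthogonal plane field, it defines an almost complex structure on $X$.

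Take $R=\R$, and let $x_i$ be the class $1$ on the twisted sector $F_i$. Then
$$
H^*_{orb}(X)=H^*(S^1\times S^3)\oplus H^*(F_1)\,x_1\oplus H^*(F_2)\,x_2.
$$
The obstruction bundles vanish. So the product is determined by the restriction maps to the $F_i$ and their adjoints. Hence the Chen--Ruan ring, with its pairing, is the same for all links. In it, $x_1^2=0$ and $x_1x_2=0$. We claim that in the model of Theorem 4.1.3,
$$
0\in\langle x_1,x_1,x_2\rangle\quad\mbox{if and only if}\quad{\rm lk}(K_1,K_2)=0.\leqno(5.1)
$$

Let $W$ be a tubular neighborhood of $F_2$ disjoint from $F_1$, and let $W'=X\setminus F_2$. The model of $X$ is the homotopy fiber product of those of $W$ and $W'$ over that of $W\cap W'$. Represent it as a fiber product of commutative differential graded algebras along surjections. Since $x_1|_W=0$ and $x_2|_{W'}=0$, these classes have representatives $(0,a)$ and $(b,0)$, whose product is zero.

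Write $(0,a^2)=d(\beta,\beta')$. Then $\beta$ is closed. The coboundary of $[\beta]\in H^1(W)$ is the class of $(0,a^2)$ in $H^2(X,W)$, which is the Gysin class of $F_1$. Pairing with a Seifert surface of $K_2$ shows that the value of $[\beta]$ on $K_2$ is a nonzero constant times ${\rm lk}(K_1,K_2)$.

Up to sign, the Massey product is represented by $(\beta b,0)$, whose class is $[\beta]|_{F_2}\,x_2$. Its indeterminacy is $H^1(X)x_1+H^1(X)x_2$, and $H^1(X)$ restricts onto the classes of $H^1(F_2)$ that vanish on $K_2$. This proves (5.1). In particular, the model need not be formal, even when all sectors are formal spaces.

\section{Some General Remarks}

The threshold $k=2$ has a simple explanation. Over configurations of $p$ points in the plane, the Vandermonde matrix trivializes the complex permutation bundle. The analogue of (4.5.1) is then $h^{pN}=0$, and no contradiction arises. Over configurations in $\R^3$, the reduced permutation bundle has a nonzero Euler class of order $p$.

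Since compactness was never assumed, Theorems 4.1.2 and 4.1.3 also apply when $X$ is only stably almost complex. One replaces $X$ by a suitable $X\times\R^l$.

Some questions about the rational theory remain open. The $\E_\infty$-model depends on the equivalence fixed in Section 4.4(b), which is chosen once for all orbifolds. It has the same binary product as the $f\E_2$-algebra, but we do not claim that the two have the same underlying $\E_2$-structure. We expect the action of $\Mb$ to recover the Gromov--Witten invariants of genus zero and degree zero, and we have not proved this. It would also be interesting to know whether the equivalence can be chosen so that the model of every closed K\"ahler orbifold is formal.

\end{document}
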